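\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\D}{{\mathcal D}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\coh}{{\operatorname{coh}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Homc}{\Hom^{\bullet}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Exceptional collections on weighted projective spaces]
{Mutations act simply transitively\\ on weighted projective spaces\\
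with slowly growing weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a field $\kk$ and a $\kk$-linear triangulated category $\D$ in which
the spaces $\Homc(E,F)=\bigoplus_s\Hom(E,F[s])$ are finite-dimensional.
Objects $E_1,\dots,E_n$ form an {\it exceptional collection\/} if
$\Homc(E_i,E_i)=\kk$ for all $i$ and $\Homc(E_j,E_i)=0$ for $i<j$.
The collection is {\it full\/} if it generates $\D$, and {\it strict\/}
if all the spaces $\Homc(E_i,E_j)$ lie in degree zero.
A {\it left mutation\/} replaces two neighbours $(E,F)$ by $(L_EF,E)$,
where $L_EF[1]$ is the cone of the evaluation map $\Homc(E,F)\ot E\to F$.
These operations generate an action of the braid group $B_n$ on exceptional
collections of length~$n$; see~\cite{Bon}.

The basic question about this action is whether it is transitive.
It first arose for projective spaces~\cite{GR}. Bondal and
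Polishchuk~\cite{BP} conjectured that in any category two full
exceptional collections are related by mutations and shifts.
For a smooth projective variety $X$ with $\rk K_0(X)=\dim X+1$ one expects
in particular that full exceptional collections consist of shifted vector
bundles. Positselski~\cite{Pos} proved this for strict collections.

Most of the positive results on transitivity concern homological dimension
one or two. They cover acyclic quivers~\cite{CB}, weighted projective
lines~\cite{Mel}, the plane~\cite{GR}, del Pezzo surfaces~\cite{KO}, and the
Hirzebruch surface $\Sigma_2$~\cite{IOU}, which is derived equivalent to
$\PP(1,1,2)$. On Fano threefolds with $\rk K_0=4$, collections of
vector bundles were treated by Polishchuk~\cite{Pol1}, building on work of
Nogin, and collections of complexes by Nordskova and Van den
Bergh~\cite{NV}.

The general conjecture is false. Chang, Haiden and Schroll~\cite{CHS} found
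counterexamples among gentle algebras, and Nordskova~\cite{Nor} found a smooth
projective threefold with infinitely many orbits.
The analogous statement for bases of $K_0$ fails for $\PP^4$ and
$\PP^6$~\cite{Eli}. Moreover, by Krah's example~\cite{Kra}, an exceptional
collection of length $\rk K_0$ need not be full.

In this paper we prove both transitivity and fullness for a class of
weighted projective spaces of arbitrary dimension.
The space $\PP(a_0,\dots,a_m)$ is always regarded as a smooth stack.
We put $n=a_0+\dots+a_m$. The line bundles $\cO(1),\dots,\cO(n)$ form a
full strict exceptional collection~\cite{Baer,AKO}.

\begin{theorem}
Let $\kk$ be any field. Suppose that $m\ge2$ and
\begin{equation}\tag{$*$}
 a_0=a_1=1,\qquad a_p<a_0+\dots+a_{p-1}\quad\text{for }\,2\le p\le m.
\end{equation}
Then every exceptional collection of $n$ objects in
$\D^b_\coh(\PP(a_0,\dots,a_m))$ is full. Up to shifts of its terms, it is
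obtained from $\cO(1),\dots,\cO(n)$ by the action of exactly one element
of~$B_n$.
\end{theorem}

For example, the Theorem applies to $\PP(1,1,1,2,4,\dots,2^{m-2})$.
An arbitrary list of weights satisfies~$(*)$ once sufficiently many ones are
put in front of it. The condition is close to being necessary: if the weights
are in increasing order and the braid group acts freely on full collections
taken up to shifts, then $a_0=1$ and $a_p\le a_0+\dots+a_{p-1}$ for all
$p\ge1$ (Remark~1).

When some weight exceeds one, the orbit contains collections which cannot be
made strict by shifts, so the theory of geometric helices~\cite{BP,Pos}
does not apply. When all weights are equal to one, we can remove the
strictness assumption from Positselski's theorem for $\PP^m$.

\begin{corollary}
Every exceptional collection of $m+1$ objects in $\D^b_\coh(\PP^m)$,
$m\ge2$, is obtained by shifts from a full strict exceptional collection of
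vector bundles.
\end{corollary}

The proof uses an action of $SL_2$ on two coordinates of weight one.
It does not settle the conjecture on vector bundles for an arbitrary variety
with $\rk K_0(X)=\dim X+1$, since such a variety may have no vector fields.
The cases of equality in~$(*)$ are not treated either.

Several ingredients are borrowed. The plan of passing to spherical twists and
then to factorizations in a free group is that of~\cite{NV}, where the
spherical objects live on an anticanonical K3 surface. We use a local
Calabi--Yau category instead, as Bridgeland does in~\cite{Bri}.
Ping-pong arguments for twists appear in~\cite{Kea}, and equivariant
$K$-theory was applied to exceptional objects in~\cite{Pol2}.
The main step here is the description of all spherical objects in Section~3,
obtained from the two highest weights of $SL_2$ in the endomorphism complex.

\section{Reduction to a Problem on Spherical Objects}

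Mutations commute with extension of the ground field. Two exceptional objects
which become isomorphic after such an extension are isomorphic, since the
space of morphisms between them is one-dimensional. So we assume that $\kk$ is
algebraically closed. We put $d=m+1$.

Condition~$(*)$ says that $a_p\le1+a_2+\dots+a_{p-1}$ for $p\ge2$.
By induction on~$p$,
\begin{equation}\label{sums}
 \Bigl\{\,\sum\nolimits_{r\in I}a_r\ :\ I\subset\{2,\dots,p\}\Bigr\}
 =\{0,1,\dots,a_2+\dots+a_p\}.
\end{equation}

Let $\La$ be the exterior algebra on generators $\xi_0,\dots,\xi_m$ of
cohomological degree one, and let $J$ be its augmentation ideal.
Give $\xi_p$ the {\it length\/} $a_p$, and let $\La_l$ be the part of
length~$l$. Thus $\La_0=\kk$, and $\La_n$ is spanned by the element
$\eps=\xi_0\cdots\xi_m$ of degree~$d$.
Tensor products follow the Koszul sign rule.

Consider finite-dimensional graded vector spaces with a decomposition
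$M=\bigoplus_{i=1}^nM_i$. We call the indices $i$ {\it vertices}.
For two such spaces put
$$
 C(M,N)=\bigoplus_{l\,\equiv\,j-i\ (\mathrm{mod}\ n)}
 \Hom_\kk(M_i,N_j)\ot\La_l .
$$
An {\it object\/} is a space $M$ with an element $\delta\in C(M,M)$ of degree
one such that $\delta^2=0$. The differential
$f\mapsto\delta_Nf-(-1)^{|f|}f\delta_M$ makes the objects into a
differential graded category with shifts and cones~\cite{BK}.
Let $\C$ be its homotopy category. Let $K_i$ be the object whose space is
$\kk$, placed at the vertex~$i$ in degree zero.

If we keep only the summands with $l=j-i$, the same construction gives a
triangulated category $\D$ with the full exceptional collection
$K_1,\dots,K_n$, and an exact functor $\iota\colon\D\to\C$.
There is an equivalence
$$
 \D\simeq\D^b_\coh(\PP(a_0,\dots,a_m))
$$
under which $K_1,\dots,K_n$ is related to $\cO(1),\dots,\cO(n)$ by mutations
and shifts; see \cite[\S2]{AKO}.
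We recall the argument, which works in any characteristic.
The line bundles identify the right-hand side with the derived category of
finite-dimensional graded $\kk[x_0,\dots,x_m]$-modules living in $n$ fixed
consecutive degrees. The simple modules form the dual exceptional collection.
They are resolved by truncated Koszul complexes, and the action of $\La$ by
contractions identifies the complexes of morphisms between these resolutions
with the spaces $\La_{j-i}$, up to quasi-isomorphism.

The supertrace of the coefficient of $\eps$ in a composition gives a perfect
pairing of complexes $C(M,N)\ot C(N,M)\to\kk[-d]$.
For $E,F\in\D$ the complex $C(\iota E,\iota F)$ is the direct sum of its parts
with $l=j-i$ and with $l=j-i+n$. Hence
\begin{equation}\label{double}
 \Hom^s_\C(\iota E,\iota F)=\Hom^s_\D(E,F)\oplus\Hom^{d-s}_\D(F,E)^* .
\end{equation}
An object $M\in\C$ is {\it spherical\/} if $\Homc(M,M)=\kk\oplus\kk[-d]$.
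By~\eqref{double}, the functor $\iota$ takes exceptional objects to spherical
ones. The twists
\begin{gather*}
 T_iM=\Cone\bigl(C(K_i,M)\ot K_i\to M\bigr),\\
 T_i^{-1}M=\Cone\bigl(M\to C(M,K_i)^*\ot K_i\bigr)[-1]
\end{gather*}
are mutually inverse autoequivalences of $\C$, and $T_iK_i\simeq K_i[1-d]$;
see \cite{ST} and \cite[\S5]{Sei}. Let $\mathbb F$ be the free group on
$t_1,\dots,t_n$. It acts on isomorphism classes of objects of $\C$, with $t_i$
acting as~$T_i$.

Reduction of $\delta$ modulo $J$ makes each $M_i$ a complex. Its cohomology
$\mu_i(M)$ is a homotopy invariant of~$M$. We call $M$ {\it minimal\/} if
$\delta$ vanishes modulo~$J$. As $J$ is nilpotent, the perturbation lemma
shows that each object is homotopy equivalent to a minimal one with the spaces
$\mu_i(M)$. Between minimal objects every coboundary vanishes modulo~$J$.
Therefore a homotopy equivalence of minimal objects is invertible.
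All this holds in $\D$ too, and $\iota$ preserves minimality.

The algebra $\La$ has its natural grading by $\Z^{m+1}$. We call an object
{\it multigraded\/} if the spaces $M_i$ carry an additional grading by
$\Z^{m+1}$ for which $\delta$ has multidegree zero.
Morphisms between multigraded objects form multigraded complexes.
Twists, mutations and minimal models inherit multigradings.

The group $G=GL_2\times\mathbb G_m^{m-1}$ acts on $\La$, the first factor on
the span of $\xi_0,\xi_1$ and the second by rescaling the other generators.
This action preserves lengths because $a_0=a_1$.
The next statement is a form of the familiar fact that rigid objects are
equivariant.

\begin{proposition}\label{rigid}
Let $(M,\delta)$ be a minimal object of $\C$ or $\D$ with $\Hom^0(M,M)=\kk$
and $\Hom^1(M,M)=0$. Then $(M,g\delta)\simeq(M,\delta)$ for every $g\in G$,
and $M$ is isomorphic to a minimal multigraded object.
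\end{proposition}

\begin{proof}
Let $Z$ be the affine scheme of all minimal differentials on the space~$M$.
Let $A$ be the group of invertible elements of degree zero in the endomorphism
algebra of $M$, taken without its differential. It is a smooth connected
group acting on $Z$ by conjugation. It is the semidirect product of the
unipotent group $A_1$ of elements equal to $1$ modulo $J$ and the group $A_0$
of graded automorphisms of the spaces~$M_i$.

A tangent vector to $Z$ at $\delta$ is a cocycle of degree one, hence a
coboundary. So the orbit map $A\to Z$ is surjective on tangent spaces, and the
orbit of $\delta$ is open. The same applies to every $g\delta$.
The preimages of these orbits under $g\mapsto g\delta$ partition the connected
group $G$ into open subsets. Thus there is only one such orbit.

Let $T\subset G$ be the diagonal torus. We have shown that the stabilizer of
$\delta$ in $A\rtimes T$ maps onto~$T$. Hence it contains a torus $T'$ which
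maps onto $T$ with finite kernel. By conjugacy of maximal tori, after
conjugating $\delta$ by an element of $A_1$ we have $T'\subset A_0\times T$.
The characters of $T'$ now grade $M$ by $\Q^{m+1}$, and $\delta$ has
multidegree zero. The object $M$ splits according to the cosets of
$\Z^{m+1}$. Since it is minimal and $\Hom^0(M,M)=\kk$, only one coset occurs.
A translation makes the grading integral.
\end{proof}

Let $R=\Z[z_0^{\pm1},\dots,z_m^{\pm1}]$, with the involution
$z_p\mapsto z_p^{-1}$. A multigraded object has a class $[M]\in R^n$, whose
coordinates are the multigraded Euler characteristics of the spaces~$M_i$.
The classes $e_i=[K_i]$ form the standard basis.
The multigraded Euler characteristics of $\Homc_\D$ and $\Homc_\C$ define
forms $\langle\ ,\ \rangle$ and $\chi$ on $R^n$, antilinear in the first
argument and linear in the second.
The first form has a unitriangular matrix. The second is given by
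$$
 \chi(e_i,e_j)=\sum_I(-1)^{|I|}\prod_{p\in I}z_p ,
$$
where $I\subset\{0,\dots,m\}$ runs over the subsets with
$\sum_{p\in I}a_p\equiv j-i\pmod n$.

For $s\in R^n$ put $r_s(v)=v-\chi(s,v)s$. This operator does not change when
$s$ is multiplied by a monomial or a sign. We have $[T_iM]=r_{e_i}[M]$.
Thus $t_i\mapsto r_{e_i}$ defines an action of $\mathbb F$ on $R^n$ which
preserves~$\chi$.

\begin{proposition}\label{free}
{\rm(a)} The action of\/ $\mathbb F$ on $R^n$ is faithful.

{\rm(b)} Let $s_1,\dots,s_n\in R^n$ satisfy $\langle s_i,s_i\rangle=1$, and
$$
 \langle s_j,s_i\rangle=0,\qquad \chi(s_i,s_j)=\langle s_i,s_j\rangle
 \qquad\text{for }\,i<j .
$$
Then $r_{s_1}\cdots r_{s_n}=r_{e_1}\cdots r_{e_n}$.
\end{proposition}

\begin{proof}
(a) Define the {\it height\/} of a multidegree $\alpha$ to be
$\alpha_0-\alpha_1$. The height of a Laurent polynomial is the greatest height
of its monomials, and the height of zero is $-\infty$. Heights add under
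multiplication. For $i\ne j$ the polynomial $\chi(e_i,e_j)$ has height
exactly one. Indeed, by~\eqref{sums}, each of the numbers $1,\dots,n-1$ is a
sum $\sum_{p\in I}a_p$ with $0\in I$ and $1\notin I$.
On the other hand, $\chi(e_i,e_i)=1-c$, where $c=(-1)^mz_0\cdots z_m$ has
height zero. For all $k\in\Z$ we have
$$
 t_i^kv=v-\frac{1-c^k}{1-c}\,\chi(e_i,v)\,e_i ,
$$
and the fraction is nonzero and of height zero when $k\ne0$.

Say that $v$ {\it peaks at\/} $j$ if its $j$-th coordinate has greater height
than all the others. If that height is $u$ and $i\ne j$, then $\chi(e_i,v)$
has height $u+1$. So $t_i^kv$ peaks at $i$ for every $k\ne0$.
Now let $g=t_{i_1}^{k_1}\cdots t_{i_r}^{k_r}$ be a nonempty reduced word.
Since $n\ge3$, we can choose $j\ne i_1,i_r$. Then $ge_j$ peaks at $i_1$, so
$ge_j\ne e_j$.

(b) Write $r_{s_i}\cdots r_{s_n}v=v-\sum_{j\ge i}c_js_j$, where the
coefficients are found recursively from
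$c_i=\chi(s_i,v)-\sum_{j>i}c_j\chi(s_i,s_j)$.
By the assumptions this recursion reads
$\chi(s_i,v)=\langle s_i,\sum_jc_js_j\rangle$.
The $s_i$ form a basis of $R^n$, as their Gram matrix is unitriangular.
Therefore
$$
 \langle x,\ v-r_{s_1}\cdots r_{s_n}v\rangle=\chi(x,v)
 \qquad\text{for all }x,v\in R^n .
$$
This determines the product independently of the $s_i$. The vectors $e_i$
satisfy the same assumptions.
\end{proof}

We regard $\mathbb F$ as a group of operators on $R^n$ from now on.
The following statement will be proved in the next section.

\begin{mainlemma}
Every spherical object of\/ $\C$ is isomorphic to a shift of $gK_i$ for some
$g\in\mathbb F$ and some vertex~$i$.
\end{mainlemma}

\begin{proof}[Proof of Theorem]
Let $E\in\D$ be exceptional. By Proposition~\ref{rigid} we may take it minimal
and multigraded. By Main Lemma, $\iota E\simeq gK_i[s]$ for some $g,i,s$.
Both sides are multigraded, and the space of morphisms between them is
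one-dimensional. So the isomorphism is homogeneous, and $[E]$ equals $ge_i$ up
to a sign and a monomial. It follows that the operator
$$
 \tau(E)=r_{[E]}=gt_ig^{-1}
$$
belongs to $\mathbb F$ and depends only on $E$ up to shift.

Suppose that $\tau(E)=t_j$. Since $\mathbb F$ is free, $i=j$ and $g$ is a
power of~$t_j$. Then $\iota E$ is a shift of $K_j$. As $E$ is minimal, its
space is one-dimensional and sits at the vertex~$j$. Thus
\begin{equation}\label{recognize}
 \tau(E)=t_j\quad\Longrightarrow\quad E\text{ is a shift of }K_j .
\end{equation}

For an exceptional pair $(E,F)$, formula~\eqref{double} gives
$\chi([E],[F])=\langle[E],[F]\rangle$. Hence $[L_EF]=-r_{[E]}[F]$ and
$$
 \tau(L_EF)=\tau(E)\,\tau(F)\,\tau(E)^{-1}.
$$
So $\tau$ turns mutations into the Hurwitz moves
$(x,y)\mapsto(xyx^{-1},x)$. Furthermore, Proposition~\ref{free}(b) applies to
the classes of any exceptional collection $E_1,\dots,E_n$, full or not.
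It gives
$$
 \tau(E_1)\cdots\tau(E_n)=t_1\cdots t_n .
$$
Passing to the abelianization of $\mathbb F$, we see that each generator is
conjugate to exactly one of the factors on the left.

We now use Artin's theorem (\cite{Art}; see \cite[Theorem~1.31]{KT}).
It says that $B_n$ acts simply transitively, by Hurwitz moves, on the set of
$n$-tuples in $\mathbb F$ whose product is $t_1\cdots t_n$ and whose entries
are conjugate to the $n$ generators in some order.
Hence exactly one braid takes $E_1,\dots,E_n$ to a collection
$E'_1,\dots,E'_n$ with $\tau(E'_j)=t_j$ for all~$j$.
By~\eqref{recognize}, this condition means that $E'_j$ is a shift of $K_j$
for all~$j$. Mutations preserve the subcategory generated by a collection,
so $E_1,\dots,E_n$ is full.
\end{proof}

\begin{remark}
Let the weights be arbitrary and in increasing order. If $a_0>1$, then
$\La_1=0$. If $a_p>l=a_0+\dots+a_{p-1}$ for some $p\ge1$, then
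$\dim\La_l=1$. In either case $\dim\Homc_\D(K_1,K_{l+1})\le1$ for some
$0<l<n$. Mutate $K_2,\dots,K_l$ to the left through $K_1$, so that $K_1$ and
$K_{l+1}$ become neighbours. This pair returns to itself, up to shifts, after
two or three mutations. So the action of the braid group is not free.
\end{remark}

\begin{remark}
Assume~$(*)$ and let $a_p$ be the first weight greater than one.
Then $\La_{a_p}$ contains both $\xi_p$ and a product of $a_p$ generators of
length one. These have different degrees, so no shifts make the collection
$K_1,\dots,K_n$ strict.
\end{remark}

\begin{proof}[Proof of Corollary]
Up to shifts, all mutations of $\cO(1),\dots,\cO(m+1)$ on $\PP^m$ are full
strict collections of vector bundles~\cite{GR,Bon}. Apply the Theorem.
\end{proof}

\section{Proof of Main Lemma}

In this section we keep only the height $\alpha_0-\alpha_1$ of each
multidegree $\alpha$. Thus $\xi_0$ has height $1$, $\xi_1$ has height $-1$,
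and the other generators and $\eps$ have height zero.
Let $\La'$ be the exterior algebra on $\xi_2,\dots,\xi_m$.
The greatest height in $\La$ is one, and the part of height one is
$\xi_0\La'$. A superscript on $M$ or on a complex of morphisms will denote the
part of a given height.

Let $(M,\delta)$ be a minimal multigraded spherical object.
The identity has height zero. So does $\Hom^d(M,M)$, by duality. Therefore
\begin{equation}\label{acyclic}
 C(M,M)^v\ \text{ is acyclic for every }v\ne0 .
\end{equation}

Let $w\in G$ send $\xi_0$ to $\xi_1$ and $\xi_1$ to $-\xi_0$, and fix~$\La'$.
It fixes $\eps$ and reverses heights in~$\La$.
Denote by $wM$ the object $(M,w\delta)$, with all heights in the space $M$
negated. By Proposition~\ref{rigid} it is isomorphic to~$M$.
The space $\Hom^0(wM,M)$ is one-dimensional, so there is a homogeneous
isomorphism
$$
 h\colon wM\longrightarrow M .
$$
Adding a constant to all heights in $M$ changes the height of $h$ by twice
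that constant. We {\it normalize\/} the heights so that $h$ has height zero.
Then they lie in a single coset of $\Z$ in $\frac12\Z$. Reducing $h$
modulo~$J$, we see that the heights in each $M_i$ are symmetric about zero.

Let $u\ge0$ be the greatest height in $M$, and put $U=M^u$.
We will use~\eqref{acyclic} first for $v=2u+1$ and then for $v=2u$.

\begin{lemma}\label{peak}
The space $U$ is concentrated at a single vertex.
\end{lemma}

\begin{proof}
Setting $\xi_0=\xi_1=0$ in $\delta$ gives a differential $\delta'$ with
coefficients in $\La'$. It preserves the heights in~$M$.
The same substitution in $h$ gives an isomorphism
$(M^{-u},\delta')\simeq(U,\delta')$.
The complex $C(M,M)^{2u+1}$ consists of the elements of $C(M,M)$ of the form
$\xi_0f$ with $f\in\Hom_\kk(M^{-u},U)\ot\La'$.
The terms of $\delta$ divisible by $\xi_0$ act on it by zero. The terms
containing $\xi_1$ but not $\xi_0$ raise the height in $M$, so they act by
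zero as well. Its differential is therefore induced by~$\delta'$.

For $2\le p\le m+1$ let $\La^{(p)}$ be the exterior algebra on
$\xi_p,\dots,\xi_m$, so that $\La^{(2)}=\La'$ and $\La^{(m+1)}=\kk$.
For $s\in\Z$ put
$$
 P(p,s)=\bigoplus_{l+s\,\equiv\,j-i\ (\mathrm{mod}\ n)}
 \Hom_\kk(U_i,U_j)\ot\La^{(p)}_l .
$$
From now on $\delta'$ denotes the restriction to $U$, which is an element of
$P(2,0)$. We have shown that $P(2,1)$, with the differential $[\delta',-]$,
is acyclic. This remains true if $\delta'$ is conjugated by an invertible
element of degree zero in $P(2,0)$.

We remove the variables from $\delta'$ one at a time by such conjugations.
Suppose that $\delta'\in P(p,0)$. Then there is a decomposition of complexes
$$
 P(2,1)=\bigoplus_{I\subset\{2,\dots,p-1\}}
 \Bigl(\,\prod_{r\in I}\xi_r\Bigr)\,P\Bigl(p,\ 1+\sum_{r\in I}a_r\Bigr).
$$
By~\eqref{sums},
\begin{equation}\label{range}
 P(p,s)\ \text{ is acyclic for }\ 1\le s\le1+a_2+\dots+a_{p-1}.
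\end{equation}
If $p\le m$, this range contains $s=a_p$ by~$(*)$.
Write $\delta'=\alpha+\xi_p\beta$, where $\alpha\in P(p+1,0)$ has degree one
and $\beta\in P(p+1,a_p)$ has degree zero.
The equation $\delta'^2=0$ gives $\alpha\beta=\beta\alpha$. So $\beta$ is a
cocycle in $P(p,a_p)$, and hence a coboundary.
Setting $\xi_p=0$, we obtain $\beta=\alpha\gamma+\gamma\alpha$ for some
$\gamma\in P(p+1,a_p)$ of degree~$-1$. Then $\xi_p\gamma\in P(p,0)$ and
$$
 (1-\xi_p\gamma)\,\delta'\,(1+\xi_p\gamma)
 =\delta'-\xi_p(\gamma\alpha+\alpha\gamma)=\alpha .
$$
So we may replace $p$ by $p+1$.

At the end $\delta'\in P(m+1,0)$. It vanishes modulo $J$, so it is zero.
Now \eqref{range} says that $P(m+1,s)=0$ for $1\le s\le n-1$.
That is, $\Hom_\kk(U_i,U_j)=0$ whenever $i\ne j$.
\end{proof}

\begin{lemma}\label{descent}
Suppose that $u>0$ and $U\subset M_i$. Let $M'$ be a minimal model of $T_iM$
or of $T_i^{-1}M$, with the inherited heights. These heights are normalized
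and do not exceed~$u$. For one of the two choices, $\dim(M')^u<\dim U$.
\end{lemma}

\begin{proof}
Let $C_+\subset C(K_i,M)$ consist of the elements vanishing modulo~$J$.
There is a filtration by subcomplexes
$$
 M_i\eps\subset C_+\subset C(K_i,M).
$$
Its outer quotients are $M_i\eps$ and $M_i$, with zero differentials.
Its middle quotient is formed by the summands $M_j\ot\La_l$ with $j\ne i$.
By Lemma~\ref{peak} and symmetry, the heights in these $M_j$ lie between
$-u+1$ and $u-1$. So the heights in $C(K_i,M)$ are at most $u$, and as a
vector space
$$
 C(K_i,M)^u=U\oplus Q\oplus U\eps ,
$$
where $Q$ is the contribution of the vertices $j\ne i$.
Every element of $Q\oplus U\eps$ is divisible by~$\xi_0$.
Let $H$ be the cohomology of the subquotient $Q$. The connecting maps
$$
 U\xrightarrow{\ a\ }H\xrightarrow{\ b\ }U\eps
$$
satisfy $ba=0$. In the same way,
$$
 C(M,K_i)^u=U'\oplus Q'\oplus U'\eps,\qquad U'=(M^{-u})^* ,
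$$
the elements of $Q'\oplus U'\eps$ are divisible by $\xi_0$, and there is a
connecting map $a'\colon U'\to H'$ to the cohomology of~$Q'$.

The trace pairing identifies $C(M,K_i)^u$, up to shift, with the dual of
$C(K_i,M)^{-u}$. The maps $w$ and $h$ identify $C(K_i,M)^{-u}$ with
$C(K_i,M)^u$. Both identifications respect the three-step filtrations.
So $H'$ is dual to $H$, and $a'$ is the transpose of $b$ up to sign.
In particular,
\begin{equation}\label{transpose}
 a'=0\quad\Longleftrightarrow\quad b=0 .
\end{equation}

Comparing heights, we also have
\begin{equation}\label{second}
 C(M,M)^{2u}=(U\ot U')\oplus(Q\ot U')\oplus(U\ot Q')\oplus(U\ot U')\eps .
\end{equation}
The tensor products are embedded by composition through $K_i$, and the
differential is given by the Leibniz rule. The composition of an element of
$Q\oplus U\eps$ with an element of $Q'\oplus U'\eps$ is zero, because
$\xi_0^2=0$. The complex~\eqref{second} is acyclic, since $u>0$.

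We first show that $H\ne0$. Otherwise the cohomology of $C_+^u$ is $U\eps$,
and the connecting map $U\to U\eps$ is an endomorphism of $U$ of degree
$1-d\ne0$. It is nilpotent, so it has a kernel. Thus $C(K_i,M)^u$ contains a
cocycle which is nonzero modulo~$J$. Since $H'=0$ too, the same is true of
$C(M,K_i)^u$. The composition of these two cocycles is a cocycle
in~\eqref{second} which is nonzero modulo~$J$. It cannot be a coboundary,
as $M$ is minimal. This is a contradiction.

Now take homogeneous elements $q\in\ker b$ and $\varphi\in U'$, with
$\varphi\ne0$. A representative $\tilde q\in Q$ of $q$ is a cocycle in
$C(K_i,M)$. The differential of $\varphi$ lies in $Q'\oplus U'\eps$, so
$\tilde q\ot\varphi$ is a cocycle in~\eqref{second}.
Choose a primitive of it, and let $f$ be the component of this primitive in
$U\ot U'$. Comparing the components in $Q\ot U'$ and in $U\ot Q'$, and passing
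to $H$ and $H'$, we get
\begin{equation}\label{two}
 (a\ot1)f=q\ot\varphi,\qquad(1\ot a')f=0 .
\end{equation}
The first equation gives $q\in\im a$. Hence $\ker b=\im a$.
If $a\ne0$, we can take $q\ne0$. Applying $1\ot a'$ to the first equation
in~\eqref{two} and $a\ot1$ to the second, we then find $q\ot a'\varphi=0$
for every $\varphi$. So $a'=0$, and $b=0$ by~\eqref{transpose}.
We conclude that either $a=0$ and $b$ is injective, or $b=0$ and $a$ is
surjective.

It remains to compute the twists. They do not change $\mu_j$ for $j\ne i$.
One of these spaces is nonzero, since $H\ne0$, and its heights are symmetric
about zero. So the heights inherited by $M'$ are normalized.

Modulo $J$, the evaluation map at the vertex $i$ is the projection
$C(K_i,M)\to M_i$, whose kernel is~$C_+$. Under the trace pairing the
coevaluation map becomes the inclusion of $M_i\eps$ in $C(K_i,M)$.
So, up to shifts of degree,
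$$
 \mu_i(T_iM)=H^\bullet(C_+),\qquad
 \mu_i(T_i^{-1}M)=H^\bullet\bigl(C(K_i,M)/M_i\eps\bigr).
$$
These spaces have heights at most $u$. Their parts of height $u$ have
dimensions
$$
 \dim U+\dim H-2\rk b\qquad\text{and}\qquad\dim U+\dim H-2\rk a .
$$
One of these numbers equals $\dim U-\dim H$, which is less than $\dim U$.
\end{proof}

\begin{proof}[Proof of Main Lemma]
By Proposition~\ref{rigid} we may take the spherical object $M$ minimal and
multigraded. Normalize its heights, and order the pairs $(2u,\dim U)$ of
nonnegative integers lexicographically. If $u>0$, Lemmas \ref{peak}
and~\ref{descent} provide a twist $T_i^{\pm1}$ which decreases this pair.
So after finitely many twists we have $u=0$.

Then $M=U$, and $M=M_i$ for some $i$ by Lemma~\ref{peak}.
Minimality gives $\delta=\eps\partial$, where $\partial$ is an endomorphism
of $M_i$ of degree $1-d$, hence nilpotent. The complex $C(M,M)$ has the form
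$\End_\kk(M_i)\to\End_\kk(M_i)\eps$. The kernel and cokernel of this map have
equal dimensions. Both are one-dimensional, because $M$ is spherical.
The kernel contains the identity. It also contains a homogeneous operator of
rank one which vanishes on $\im\partial$ and takes values in $\ker\partial$.
Hence $\dim M_i=1$, and $M$ is a shift of~$K_i$.
\end{proof}

\end{document}
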